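\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{question}[Th]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\id}{\mathrm{id}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\par\smallskip}

\begin{document}

\title{\bf Bilipschitz unknotting in codimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small {\bf Abstract.}
Let $n-k\ge 3$. Then every $L$-bilipschitz embedding of $\R^k$ in $\R^n$ extends to a bilipschitz homeomorphism of $\R^n$ whose constant depends only on $L$ and $n$. Lipschitz submanifolds of codimension at least three are locally flat in the Lipschitz sense. For $n\ge5$ and every $k<n$, we also characterize the quasisymmetric embeddings of $\R^k$ that extend to quasiconformal homeomorphisms of $\R^n$.}

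\vspace{3mm}
\noindent{\small {\bf Mathematics Subject Classification (2020).} 30C65, 30L10, 57N35, 57N45.}

\vspace{3mm}
\noindent{\small {\bf Key words.} Bilipschitz extension, quasisymmetric embedding, unknotting, solid family.}

\section{Introduction}\label{s1}

Every bilipschitz embedding of the line in the plane is the restriction of a bilipschitz homeomorphism of the plane. This was proved by Tukia \cite{T1}, \cite{T2} and by Jerison and Kenig \cite{JK}; see Kovalev \cite{Ko} for the size of the constants. The extension problem asks for which $1\le k<n$ the same holds for all bilipschitz embeddings $\R^k\to\R^n$. Throughout, $\R^k$ is regarded as the subspace $\R^k\times\{0\}$ of $\R^n$.

In codimension two, smooth knots are counterexamples. In codimension one there are wild bilipschitz surfaces in $\R^3$. Topological flatness does not suffice either: Tukia \cite[Section 15]{T1} found a bilipschitz embedding of $S^2$ in $\R^3$ that has a homeomorphic extension but no quasisymmetric one.

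In codimension at least three, piecewise linear spheres and locally flat topological spheres are unknotted, by the theorems of Zeeman \cite{Z} and Stallings \cite{St}. The taming theorems recalled in Section \ref{s2} show that a bilipschitz embedding then has a homeomorphic extension. That extension comes from an infinite process with no Lipschitz control. Whether it can be made bilipschitz, even locally, is a basic question of Lipschitz topology in the sense of Luukkainen and V\"ais\"al\"a \cite{LV}. To our knowledge it has remained open. Our main result answers it in all dimensions.

\begin{Th}\label{main}
Let $n-k\ge3$. Every $L$-bilipschitz embedding $f:\R^k\to\R^n$ extends to an $L'$-bilipschitz homeomorphism of $\R^n$, where $L'$ depends only on $L$ and $n$.
\end{Th}

The bound on the codimension is sharp. The earlier extension theorems in higher dimensions that we know need a further hypothesis. Tukia and V\"ais\"al\"a treated embeddings with $f(\R^k)=\R^k$ \cite{TV1} and embeddings with $L$ close to $1$ \cite{TV3}. Azzam and Schul \cite{AS} treated maps that are nearly affine at all scales. Gauld and V\"ais\"al\"a \cite{GV} start from local Lipschitz or quasiconformal flatness. Birbrair, Fernandes and Jelonek \cite{BFJ} work with semialgebraic sets, for $n$ large compared with $k$. An arbitrary $f$ can be extended by Klee's graph trick, but only after $\R^n$ is replaced with $\R^{n+k}$.

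\begin{Cor}\label{cor1}
Let $n-k\ge3$.

\noindent\emph{(1)} Every $L$-bilipschitz embedding $S^k\to S^n$ extends to a bilipschitz homeomorphism of $S^n$, with constant depending only on $L$ and $n$.

\noindent\emph{(2)} Let $U\subset\R^k$ be open and $f:U\to\R^n$ a locally bilipschitz embedding. Then every point of $U$ has a neighborhood in $U$ on which $f$ agrees with a bilipschitz homeomorphism of $\R^n$.
\end{Cor}

Part (2) says that a Lipschitz submanifold without boundary, of codimension at least three, is locally Lipschitz flat.

Quasisymmetric embeddings behave differently. For $n\ge3$ they can be wild in every codimension, as V\"ais\"al\"a showed \cite{V1}. To state our criterion, define the \emph{rescalings} of a quasisymmetric embedding $f$ by
\begin{equation}\label{resc}
f_z(y)=\frac{f(x+ty)-f(x)}{s(z)},\qquad s(z)=|f(x+te_1)-f(x)|,
\end{equation}
where $z=(x,t)\in\R^k\times(0,\infty)$. A \emph{weak tangent} of $f$ is a locally uniform limit of any sequence of rescalings. A closed set $A\subset\R^n$ is \emph{1-LCC} if every neighborhood $U$ of a point of $A$ contains a neighborhood $V$ of that point such that loops in $V\setminus A$ contract in $U\setminus A$.

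\begin{Th}\label{qs}
Let $n\ge5$, $1\le k<n$, and let $f:\R^k\to\R^n$ be a quasisymmetric embedding. The following are equivalent:

\noindent\emph{(a)} $f$ extends to a quasiconformal homeomorphism of $\R^n$;

\noindent\emph{(b)} some compact set of homeomorphisms of $\R^n$ contains an extension of every rescaling of $f$.

\noindent If $n-k\ne2$, they are also equivalent to:

\noindent\emph{(c)} the image of every weak tangent of $f$ is 1-LCC.

\noindent If $f$ is bilipschitz and satisfies \emph{(b)}, then it has a bilipschitz extension.
\end{Th}

In (b), the extensions of different rescalings need not be related to each other.

\begin{Cor}\label{cor2}
Let $n\ge5$. A quasisymmetric embedding $\R^k\to\R^n$ whose image has Assouad dimension less than $n-2$ extends to a quasiconformal homeomorphism of $\R^n$.
\end{Cor}

Our strategy is the one that Xie \cite{X}, following Tukia and V\"ais\"al\"a \cite{TV1}, used for quasiisometries of negatively curved manifolds. One first builds, from the boundary map, a homeomorphism $F$ such that $F$ and $F^{-1}$ are merely uniformly continuous in a metric of hyperbolic type. Sullivan's theory \cite{Su} then makes $F$ bilipschitz in that metric. Here the boundary map is $f$, and the metric is the quasihyperbolic metric of $\R^n\setminus\R^k$. This space is isometric to $\mathbb H^{k+1}\times S^{n-k-1}$.

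In \cite{X}, the geodesics issuing from one ideal point give a formula for $F$. The sphere factor prevents this in our case. We have one topological flattening of $f$ for each point of $\mathbb H^{k+1}$, and we must fit these together without losing compactness. The obstructions are bounded cocycles on $\mathbb H^{k+1}$. Summing along the geodesics from the ideal point gives them bounded primitives.

Several ideas are borrowed. The description of topological neighborhoods by homeomorphisms of $\R^n$ fixing $\R^k$ is due to Rourke and Sanderson \cite{RS}. For bounded cochains in bounded geometry and in negative curvature, see \cite{BW} and \cite{Ge}. Real cochains are rounded to integral ones for a similar purpose in \cite{CDMW}.

Section \ref{s2} collects the results that we quote. Section \ref{s3} contains the obstruction theory. The map $F$ is defined in Section \ref{s4}, and its compactness is proved in Section \ref{s5}. Section \ref{s6} completes the proofs for $n\ge5$. Sullivan's theory is not available for $n=4$, and Section \ref{s7} treats that case directly. Section \ref{s8} lists some questions.

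\section{Preliminaries}\label{s2}

\head{Various maps}

We write $B(x,r)$ for a closed ball, $B(r)=B(0,r)$, and $N(K,r)$ for the closed $r$-neighborhood of a set $K\subset\R^n$.

Let $\eta$ be a homeomorphism of $[0,\infty)$. An embedding $f$ is \emph{$\eta$-quasisymmetric} if $|x-y|\le t|x-w|$ implies $|f(x)-f(y)|\le\eta(t)|f(x)-f(w)|$. The $\eta$-quasisymmetric embeddings $\R^k\to\R^n$ with $f(0)=0$ and $|f(e_1)|=1$ form a compact set for uniform convergence in the spherical metric.

Following \cite{TV2}, we call a family of embeddings of a compact space \emph{solid} if its closure in the uniform topology is compact and consists of embeddings. We often use the following consequence of invariance of domain. For a solid family of embeddings $h$ of an $n$-ball in $\R^n$, the image of a subball $B(y,r)$ contains $B(h(y),r')$, where $r'>0$ depends only on $r$ and the family.

For $z=(x,t)$ put $A_z(y)=x+ty$. If $F$ is defined on a subset of $\R^n$ and agrees there with $f$ on $\R^k$, we define its rescaling by $F_z=(F\circ A_z-f(x))/s(z)$, as in \eqref{resc}.

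\head{Flat embeddings}

Let $\cH$ be the group of orientation preserving homeomorphisms of $\R^n$, with the topology of uniform convergence in the spherical metric. This agrees with the compact-open topology, and $\cH$ is a completely metrizable topological group. Let $G\subset\cH$ be the subgroup that fixes $\R^k$ pointwise. An embedding of $\R^k$ is \emph{flat} if it extends to an element of $\cH$. We give the flat embeddings the topology of uniform spherical convergence.

\begin{Th}\label{taming}
Let $n\ge5$ and $n-k\ne2$.

\noindent\emph{(1)} A proper embedding $\R^k\to\R^n$ with 1-LCC image is flat. If $n-k\ge3$, an embedding of a closed cube of $\R^k$ with 1-LCC image also extends to an element of $\cH$.

\noindent\emph{(2)} Let $e$ be a flat embedding and $\mathcal U$ a neighborhood of the identity in $\cH$. Every flat embedding close enough to $e$ has the form $h\circ e$ with $h\in\mathcal U$.
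\end{Th}

These are the classical taming and local unknotting theorems, applied in $S^n=\R^n\cup\{\infty\}$; see the book \cite{DV}. In codimension at least three they come from \cite{BS}, \cite{M}, \cite{E}, \cite{St} and \cite{Z}. In codimension one, (1) combines theorems of \v Cernavski\u\i, Daverman, Cantrell and Brown; for (2) see \cite{PS} and \cite[Chapter 7]{DV}.

\begin{Th}\label{group}
Let $n\ge5$ and $1\le k<n$. Then $G$ is locally contractible and path connected.
\end{Th}

Local contractibility is proved in \cite[Section 7]{EK}. Connectedness is the statement that the group usually denoted $\mathrm{Top}_{n,k}$ has two components. For $n-k\ge3$, the space $\mathrm{Top}_n/\mathrm{Top}_{n,k}$ is simply connected \cite{RS}, \cite{L}, so this follows from the stable homeomorphism theorem \cite{Ki}. For $n-k=2$ see \cite{KS}. For $n-k=1$ it is the Alexander trick.

\begin{Le}\label{lift}
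Let $n\ge5$ and $n-k\ne2$. For every compact set $\mathcal E$ of flat embeddings, some compact subset of $\cH$ contains an extension of each member of $\mathcal E$.
\end{Le}

\begin{proof}
Fix a complete metric on $\cH$. The restriction map $r$ from $\cH$ onto the flat embeddings is open, by Theorem \ref{taming}(2). We can therefore choose finite sets $\cK_1,\cK_2,\dots$ in $\cH$ successively with two properties. The images under $r$ of the open $2^{-i}$-balls about the points of $\cK_i$ cover $\mathcal E$, and $\cK_{i+1}$ lies in the union of these balls. The closure of $\bigcup\cK_i$ is complete and totally bounded. Its image under $r$ contains $\mathcal E$.
\end{proof}

\begin{Le}\label{dim}
A closed set $A\subset\R^n$ of Hausdorff dimension less than $n-2$ is 1-LCC.
\end{Le}

\begin{proof}
Let $V$ be an open ball. A loop in $V\setminus A$ is homotopic there to a polygonal loop, which bounds a piecewise linear singular disc $D\subset V$. The set of differences $A-D$ has dimension less than $n$. So arbitrarily small translates of $D$ miss $A$.
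\end{proof}

\head{Cutting off embeddings}

The next lemma is a uniform version of the deformation theorem of Edwards and Kirby.

\begin{Le}\label{cut}
For each $a>0$ there is $\delta=\delta(a,n)>0$ with the following property. Let $K\subset\R^n$ be compact. To every embedding $h:N(K,a)\to\R^n$ that moves points by at most $\delta$, one can assign $\Theta(h)\in\cH$ so that:

\noindent\emph{(1)} $\Theta(h)=h$ on $K$, and $\Theta(h)=\id$ outside $N(K,a)$;

\noindent\emph{(2)} $\Theta$ is continuous and sends the inclusion to the identity;

\noindent\emph{(3)} if $h^{\pm1}$ have modulus of continuity $\omega$, then $\Theta(h)^{\pm1}$ have a modulus of continuity depending only on $\omega$, $a$ and $n$.

\noindent For the embeddings $h$ that fix $N(K,a)\cap\R^k$ pointwise, there is such an assignment with values in $G$.
\end{Le}

\begin{proof}
By \cite[Theorem 5.1 and Section 7]{EK}, assignments satisfying (1) and (2) exist for any fixed compact set and neighborhood, with $\delta$ depending on these sets. They have a further property. If $h$ is the identity on a prescribed neighborhood of a closed set, then $\Theta(h)$ can be kept equal to the identity on that set. In the relative case, note that after a slight shrinking of the domain no point outside $\R^k$ is mapped into $\R^k$, since $h$ is injective.

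Tile $\R^n$ by the cubes of a lattice of mesh $a/(100n)$. Color them with $5^n$ colors so that the triples of cubes of one color are disjoint. Treat the colors in turn. For each cube of the current color that meets $K$, cut off $h$ inside its triple, keeping $h$ on a neighborhood of the cube. Let $g$ be the product of these homeomorphisms, and replace $h$ by $g^{-1}h$. By the further property, the new $h$ remains the identity on slightly smaller neighborhoods of the cubes treated earlier. Let $\Theta(h)$ be the product of the $5^n$ maps $g$.

Up to translation, only finitely many local assignments are used. They are continuous, so they take compact families to compact families. Hence $\delta$ and the modulus in (3) do not depend on $K$.
\end{proof}

\begin{Le}\label{isot}
Let $K$ be compact and let $h_u:N(K,a)\to\R^n$, $0\le u\le1$, be embeddings, with $h_0$ the inclusion. Suppose that $(u,y)\mapsto h_u(y)$ and all $h_u^{-1}$ have modulus of continuity $\omega$. Then some $g\in\cH$ equals $h_1$ on $K$ and is the identity outside $\bigcup_u h_u(N(K,a))$. The maps $g^{\pm1}$ have a modulus of continuity depending only on $\omega$, $a$ and $n$.
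\end{Le}

\begin{proof}
There is $a'=a'(\omega,a)>0$ with $N(h_u(K),a')\subset h_u(N(K,a))$ for all $u$. Divide $[0,1]$ at points $u_i$, in number depending only on $\omega,a,n$, so that Lemma \ref{cut} applies to $h_{u_{i+1}}h_{u_i}^{-1}$ on $N(h_{u_i}(K),a')$. Compose the resulting homeomorphisms.
\end{proof}

\head{Flexible sheaves}

We use Gromov's continuous sheaves \cite[Section 2.2]{Gr}. Such a sheaf $\cS$ on a space $V$ is specified by its families of sections parametrized by compact polyhedra. For compact $K\subset V$, $\cS(K)$ denotes the sections near $K$. A \emph{formal section} is a continuous family of germs $\varphi_v\in\cS(\{v\})$, $v\in V$. The germs of a section form a formal section.

\begin{Th}[{\cite[2.2.1 and 2.2.2]{Gr}}]\label{gromov}
Let $\cS$ be a continuous sheaf on a compact polyhedron $V$. Suppose that $\cS(K)\to\cS(K')$ is a Serre fibration for all sufficiently small compact sets $K'\subset K$. Then the map from sections over $V$ to formal sections over $V$ is a weak homotopy equivalence.
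\end{Th}

We only need that this map is a bijection on path components.

\head{The quasihyperbolic metric}

The quasihyperbolic metric of a domain $D\subsetneq\R^n$ has length element $|dy|/d(y,\partial D)$. The following theorem rests on Sullivan's work. Its proof is the one adapted to Hadamard manifolds in \cite{X}.

\begin{Th}[{\cite[Section 7]{TV2}}]\label{tv}
Let $n\ne4$, and let $F:D\to D'$ be a homeomorphism between proper subdomains of $\R^n$. Suppose that $F^{\pm1}$ have modulus of continuity $\omega$ in the quasihyperbolic metrics. Then, in these metrics, $F$ is within distance $1$ of an $M$-bilipschitz homeomorphism $D\to D'$, where $M=M(\omega,n)$.
\end{Th}

\section{A bounded family of flattenings}\label{s3}

Put $Q=[0,1]^k$ and $Q^+=[-1,2]^k$. In Sections \ref{s3}--\ref{s5} we assume $n\ge5$ and fix a family $\cF$ of flat embeddings of $\R^k$ such that:

\medskip
\noindent$(*)$ each $f\in\cF$ is $\eta$-quasisymmetric on $Q^+$, and one compact subset of $\cH$ contains an extension of $f_z$ for all $f\in\cF$ and $z\in Q\times(0,1]$.
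\medskip

\noindent A quantity is \emph{uniform} if it depends only on $\cF$. We usually omit $f$ from the notation.

For $x\ne x'$ in $Q$ and $t,t'\in(0,1]$, quasisymmetry gives
\begin{equation}\label{scale}
s(x,t)\le\eta(t/t')\,s(x,t'),\qquad s(x,t)\le\eta\Big(\frac{t}{|x-x'|}\Big)\,|f(x)-f(x')|.
\end{equation}
It also shows that rescalings at two points of $Q\times(0,1]$ at bounded hyperbolic distance differ by similarities from a uniform compact set.

\head{Bounded cochains}

Let $Q_j$ be the subdivision of $Q$ into cubes of side $2^{-j}$, $j\ge0$. We make $Q\times(0,1]$ a cell complex $\cC$. For each face $\sigma$ of $Q_j$ it has a horizontal cell $\sigma\times\{2^{-j}\}$ and a vertical cell $\sigma\times[2^{-j-1},2^{-j}]$. This complex is contractible, and each cell has a bounded number of faces.

\begin{Le}\label{cochain}
Let $d\ge2$ and let $\Sigma$ be a finite subset of an abelian group $\Pi$. There is a finite set $\Sigma'\subset\Pi$ such that every $d$-cocycle on $\cC$ with values in $\Sigma$ is the coboundary of a cochain with values in $\Sigma'$.
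\end{Le}

\begin{proof}
We first find a real primitive $b$ of a bounded real $d$-cocycle $c$, with $\|b\|\le C(k)\|c\|$ in the supremum norm.

Let $S:C^*(Q_{j+1})\to C^*(Q_j)$ be dual to subdivision. There are a cochain map $I:C^*(Q_j)\to C^*(Q_{j+1})$ and an operator $J$ of degree $-1$ on $C^*(Q_{j+1})$ with
$$SI=\id,\qquad \id-IS=\delta J+J\delta,\qquad SJ=0,\qquad \|J\|\le C(k),$$
and with $\|I\|\le2^{-i}$ in degree $i$. Indeed, for $k=1$, let $I$ interpolate $0$-cochains linearly and divide the value on an edge equally between its halves. Let $Ju$ vanish at the old vertices and equal $(u(\text{left half})-u(\text{right half}))/2$ at each midpoint. For general $k$, take the tensor power of $I$ and the usual homotopy $\sum\pm(IS)\otimes\dots\otimes(IS)\otimes J\otimes\id\otimes\dots\otimes\id$.

Write $u_j\in C^d(Q_j)$ and $v_j\in C^{d-1}(Q_j)$ for the values of $c$ on the horizontal and the vertical cells. With suitable orientations, the cocycle condition reads
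$$\delta u_j=0,\qquad u_j-Su_{j+1}=\delta v_j.$$
Choose $p_0$ on the cube $Q_0$ with $\delta p_0=u_0$ and $\|p_0\|\le C(k)\|c\|$. Set
$$p_{j+1}=I(p_j-v_j)+Ju_{j+1}.$$
By induction, $\delta p_{j+1}=ISu_{j+1}+\delta Ju_{j+1}=u_{j+1}$. Also $p_j-Sp_{j+1}=v_j$. So $c=\delta b$, where $b$ is given by the $p_j$ on horizontal cells and vanishes on vertical cells. Since $d-1\ge1$,
$$\|p_{j+1}\|\le\tfrac12\|p_j\|+C(k)\|c\|.$$
This proves the bound on $b$.

Suppose next that $c$ is integral. As $\cC$ is contractible, $c=\delta b'$ for an integral cochain $b'$, and $b-b'=\delta a$ for a real cochain $a$. Then
$$b'+\delta\lfloor a\rfloor=b-\delta(a-\lfloor a\rfloor)$$
is an integral primitive of $c$, bounded in terms of $\|c\|$ and $k$.

Finally, the subgroup generated by $\Sigma$ is a finite sum of cyclic groups. We have just treated the infinite summands. On a finite summand any primitive will do.
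\end{proof}

\head{The family}

Let $E_f\subset\cH$ be the set of extensions of $f$. It is a left coset of $G$. Since $G$ is a path connected group, $E_f$ is a simple space, and left translation identifies $\pi_i(E_f)$ canonically with $\pi_i(G)$.

For each cell $\sigma$ of $\cC$, choose a vertex $z(\sigma)$ of greatest height. Translating and dilating this vertex to $(0,1)$ identifies $\sigma$ with one of finitely many model cells. Suppose that for each $f\in\cF$ we have a continuous map $\Phi$ from a skeleton of $\cC$ to $E_f$. We call $\Phi$ \emph{bounded} if the maps
$$\sigma\ni w\longmapsto\Phi(w)_{z(\sigma)}\in\cH,$$
for all $f$ and all cells $\sigma$ of the skeleton, form a precompact family on each model cell.

\begin{Prop}\label{family}
There is a bounded choice of maps $\Phi:Q\times(0,1]\to E_f$, $f\in\cF$.
\end{Prop}

\begin{proof}
Condition $(*)$ gives a bounded $\Phi$ on the vertices. Suppose that $\Phi$ is defined and bounded on the $(d-1)$-skeleton. For a $d$-cell $\sigma$ and $z=z(\sigma)$, define $\gamma_\sigma:\partial\sigma\to G$ by
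$$\gamma_\sigma(w)=A_z^{-1}\Phi(z)^{-1}\Phi(w)A_z=(\Phi(z)_z)^{-1}\,\Phi(w)_z.$$
These maps form a precompact family on each model cell.

Choose a closed neighborhood $\mathcal U$ of the identity that contracts to the identity in $G$. There are finitely many members $\gamma_i$ of the family such that every $\gamma_\sigma$ is a pointwise product $\gamma_i\cdot u$, with $u$ taking values in $\mathcal U$. Contracting $u$ gives a homotopy from $\gamma_\sigma$ to $\gamma_i$, and these homotopies form a precompact family. Two conclusions follow. The $\gamma_\sigma$ lie in finitely many homotopy classes. If they are all null-homotopic, then they have a precompact family of extensions over the cells, and $\Phi$ has a bounded extension to the $d$-skeleton.

For $d=1$ we are done, because $G$ is path connected. Let $d\ge2$, and let $c$ be the obstruction cocycle of $\Phi$, with values in $\pi_{d-1}(G)$. Conjugation by $A_z$ is homotopic to the identity of $G$, since $z$ can be joined to $(0,1)$. Hence $c(\sigma)=[\gamma_\sigma]$. So $c$ takes values in a finite set that does not depend on $f$. By Lemma \ref{cochain}, $c=\delta b$, where the values of $b$ also lie in a finite set independent of $f$.

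For each of these values and each model $(d-1)$-cell $\tau$, fix a map $\beta:(\tau,\partial\tau)\to(G,\id)$ that represents its negative. On every $(d-1)$-cell $\tau$ replace $\Phi(w)$ by
$$\Phi(w)\,A_{z(\tau)}\,\beta(w)\,A_{z(\tau)}^{-1},$$
with $\beta$ chosen according to $b(\tau)$. The new $\Phi$ is still bounded, and its obstruction cocycle is $c-\delta b=0$. It therefore has a bounded extension to the $d$-skeleton. The induction ends at $d=k+1$.
\end{proof}

\section{Constructing the map $F$}\label{s4}

The flattening $\Phi(x,t)$ is controlled only at the location $x$ and the scale $t$. We first combine the flattenings of each scale into one embedding of a tube about $Q$. Then we join the tubes of different scales.

\head{One tube at each scale}

We apply Theorem \ref{gromov} on the torus $\T=\R^k/\Z^k$, to a sheaf whose definition includes the uniformity that we need. For compact $K\subset\T$ put
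$$K_j=\{x\in Q:\ 2^jx \bmod\Z^k\in K\}.$$
Let $P$ be a compact polyhedron. A \emph{$P$-family in $\cS(K)$} consists of a number $c>0$ and maps
$$F^j_p:N(K_j,c2^{-j})\to\R^n\qquad(f\in\cF,\ j\ge0,\ p\in P)$$
that agree with $f$ on $\R^k$ and satisfy the following condition. The maps
$$P\times B(c)\to P\times\R^n,\qquad (p,y)\mapsto\big(p,(F_p^j)_{(x,2^{-j})}(y)\big),$$
for all $f$, $j$ and $x\in K_j$, form one solid family. Two $P$-families are identified if they agree after $c$ is decreased.

The set $2^jQ$ is a union of unit lattice cubes, and $2^jK_j$ meets all of them in translates of one compact set. Hence a family over $K$ is defined over a neighborhood of $K$. For the same reason, families over two compact sets that agree over the intersection can be glued, after $c$ is decreased. So $\cS$ is a continuous sheaf on $\T$.

\begin{Le}\label{inj}
After $c$ is decreased, the maps $F^j_p$ of a $P$-family are embeddings. For each $R$, their rescalings at the points $(x,2^{-j})$, $x\in K_j$, restricted to the part of the domain in $B(R)$, have a common modulus of continuity, and so do the inverses of these restrictions.
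\end{Le}

\begin{proof}
Let $c'<c/2$, let $x,x'\in K_j$, and take $y\in B(x,c'2^{-j})$ and $y'\in B(x',c'2^{-j})$. If $|x-x'|\le c2^{-j-1}$, both points lie in $B(x,c2^{-j})$, where solidity applies. Otherwise let $s$ be the larger of $s(x,2^{-j})$ and $s(x',2^{-j})$. By \eqref{scale}, $|f(x)-f(x')|\ge s/\eta(2/c)$. For small $c'$, equicontinuity puts $F^j_p(y)$ and $F^j_p(y')$ within $s/(3\eta(2/c))$ of $f(x)$ and $f(x')$ respectively. So they are at least that far apart.
\end{proof}

\begin{Le}\label{flex}
If $K'\subset K\subset\T$ are compact and $K$ has diameter less than $1/4$, then $\cS(K)\to\cS(K')$ is a Serre fibration.
\end{Le}

\begin{proof}
Let $(F^j_p)$ be a $P$-family over $K$. Let $(F^j_{p,u})$, $0\le u\le1$, be a homotopy of its restriction to $K'$. The set $K_j$ is a union of well separated pieces, one for each lift of $K$ that meets $2^jQ$. We treat each piece separately, after translating it and dilating it by $2^j$. Only finitely many pairs $(Y,Y')$ of rescaled pieces of $(K_j,K'_j)$ occur. If $Y'$ is empty we use the constant homotopy.

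By Lemma \ref{inj}, the rescaled maps $h_{p,u}=(F^j_p)^{-1}F^j_{p,u}$ are embeddings of a fixed neighborhood of $Y'$. They form a solid family, with the parameters included. They fix $\R^k$, and $h_{p,0}$ is the inclusion. Their images contain $N(Y',2a)$ for some fixed $a>0$.

Choose $0=u_0<\dots<u_r=1$, the same for all pieces, so that Lemma \ref{cut} applies to $h_{p,u}h_{p,u_i}^{-1}$ and the compact set $N(Y',a)$ whenever $u_i\le u\le u_{i+1}$. Using the relative form of that lemma, define $g_{p,0}=\id$ and
$$g_{p,u}=\Theta(h_{p,u}h_{p,u_i}^{-1})\circ g_{p,u_i}\in G\qquad(u_i\le u\le u_{i+1}).$$
The maps $(p,u)\mapsto g_{p,u}$ form a precompact family, because $\Theta$ is continuous. Moreover $g_{p,u}=h_{p,u}$ on a fixed smaller neighborhood of $Y'$. Since $g_{p,u}$ fixes $Y$, the maps $F_p^j\circ g_{p,u}$ are defined on a fixed neighborhood of $Y$. They give the required homotopy over $K$.
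\end{proof}

From now on write $N_j(c)=N(Q,c2^{-j})$.

\begin{Prop}\label{tubes}
There is a section $(F^j)_{j\ge0}$ of $\cS$ over $\T$ that is joined by a path of sections to the shifted section $(F^{j+1})_{j\ge0}$.
\end{Prop}

\begin{proof}
Since $\T$ is compact, a formal section can be described as follows. For some $c>0$, it assigns to each $f$, each $j$ and each $x\in\R^k\cap N_j(c)$ an embedding $\varphi^j_x$ of $B(x,c2^{-j})$ that agrees with $f$ on $\R^k$. The maps $(x,y)\mapsto(x,\varphi^j_x(y))$, rescaled near the points of $Q$ at scale $2^{-j}$, must form a solid family. Paths of formal sections are described in the same way. This description does not involve the lattice. Thus the shift $j\mapsto j+1$, with $c$ halved, acts on sections, on formal sections and on paths of them.

Let $\bar x$ be the point of $Q$ nearest to $x$. By Proposition \ref{family},
$$\varphi^j_x(\theta)=\Phi(\bar x,2^{-j-\theta}),\qquad0\le\theta\le1,$$
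is a path of formal sections, and $\varphi(1)$ is the shift of $\varphi(0)$. By Lemma \ref{flex} and Theorem \ref{gromov}, some section $(F^j)$ is joined to $\varphi(0)$ through formal sections. Its shift is then joined to $\varphi(1)$. So the section and its shift lie in the same path component of formal sections. By Theorem \ref{gromov} again, they lie in the same path component of sections.
\end{proof}

We denote this path, in the $j$-th place, by $F^u$, $j\le u\le j+1$. Fix a uniform $c\in(0,1)$ such that these maps are defined on $N_j(c)$, agree at integer values of $u$ where both definitions apply, and satisfy Lemma \ref{inj}.

\head{Joining the tubes}

\begin{Le}\label{nest}
There is a uniform integer $m\ge2$ such that
$$F^u\big(B(x,c2^{-j-m})\big)\subset F^j\big(B(x,c2^{-j}/4)\big)$$
for all $x\in Q$, $j\ge0$ and $j\le u\le j+m$.
\end{Le}

\begin{proof}
The set on the right contains $B(f(x),\rho\,s(x,2^{-j}))$ for a uniform $\rho>0$. Let $i\le u\le i+1$, where $j\le i<j+m$. Let $\omega$ be a bounded modulus of continuity for the rescaled maps. By \eqref{scale}, the set on the left lies within
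$$\omega(c2^{i-j-m})\,\eta(2^{j-i})\,s(x,2^{-j})$$
of $f(x)$. The first two factors are bounded. At least one of the two exponents is at most $-m/2$, so the product of these factors is less than $\rho$ for large $m$.
\end{proof}

Put $U_j=N_j(c/2)$. From now on $j$ and $l$ denote nonnegative multiples of $m$.

By Lemma \ref{nest}, the maps $(F^j)^{-1}F^u$, $j\le u\le j+m$, form an isotopy of $N_{j+m}(c)$ inside $N_j(c/4)$. It starts at the inclusion and moves points by at most $2^{-j}$. By Lemma \ref{inj}, after dilation by $2^j$ it satisfies the hypotheses of Lemma \ref{isot} uniformly. We obtain $g_j\in\cH$ with
\begin{equation}\label{gj}
g_j=(F^j)^{-1}F^{j+m}\ \text{ on }U_{j+m},\qquad g_j=\id\ \text{ outside }N_j(c/4).
\end{equation}
The maps $y\mapsto2^jg_j^{\pm1}(2^{-j}y)$ have a uniform modulus of continuity. As $g_j$ fixes $Q$, it moves points by at most $C2^{-j}$, with $C$ uniform.

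Define $F:U_0\to\R^n$ by
$$F=F^j\circ g_j\ \text{ on }U_j\setminus U_{j+m},\qquad F=f\ \text{ on }Q.$$
By \eqref{gj}, the formulas match along the boundaries of the $U_j$.

\section{$F$ is solid at all scales}\label{s5}

\begin{Prop}\label{solid}
The map $F$ is an embedding, and it equals $F^0$ near $\partial U_0$. The maps $F_z|_{B(c/2)}$, for $f\in\cF$ and $z\in Q\times(0,1]$, form a solid family.
\end{Prop}

\begin{proof}
For $j<l$ consider the embedding
$$F^{j,l}=F^j\circ g_j\circ g_{j+m}\circ\dots\circ g_{l-m}:U_j\to\R^n.$$
By \eqref{gj}, it equals $F$ on $U_j\setminus U_l$ and $F^l$ on $U_l$. For fixed $l-j$, the conclusion of Lemma \ref{inj} holds for its rescalings at the points $(x,2^{-j})$.

Let $w_l=g_l\circ g_{l+m}\circ\cdots$. At each point all but finitely many factors act trivially, so $w_l$ is well defined. It maps $U_l$ into itself, is the identity elsewhere, and moves points by at most $2C2^{-l}$. We have
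\begin{equation}\label{fact}
F=F^{j,l}\circ w_l\quad\text{on }U_j.
\end{equation}

Let $y\in U_l$, and let $x$ be the nearest point of $Q$. Both $y$ and $w_l(y)$ lie in $U_l\cap B(x,(2C+1)2^{-l})$. By Lemma \ref{inj} and \eqref{scale},
$$|F(y)-F^{j,l}(y)|=|F^l(w_l(y))-F^l(y)|\le C's(x,2^{-l})\le C'\eta(2^{j-l})\,s(x,2^{-j})$$
with $C'$ uniform. Thus, on bounded sets, the rescalings of $F$ at scale $2^{-j}$ are uniformly approximated by those of $F^{j,l}$ as $l-j\to\infty$. They are therefore equicontinuous.

Now let $y,y'\in U_j$ with $|y-y'|\ge\epsilon2^{-j}$. Choose $l-j$, depending only on $\epsilon$ and $C$, so that $|w_l(y)-w_l(y')|\ge\epsilon2^{-j-1}$. By \eqref{fact}, $F(y)\ne F(y')$. If $y$ and $y'$ lie in $B(x,c2^{-j-1})$ with $x\in Q$, then \eqref{fact} also gives
$$|F(y)-F(y')|\ge\epsilon's(x,2^{-j}),$$
where $\epsilon'>0$ depends only on $\epsilon$ and $\cF$.

This proves that $F$ is an embedding, and proves solidity at the scales $2^{-j}$. Every $t\in(0,1]$ satisfies $2^{-j-m}<t\le2^{-j}$ for some $j$, so the remaining scales follow.
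\end{proof}

\section{Modifying $F$}\label{s6}

\begin{Le}\label{modify}
Let $n\ge5$, and let $A$ be $\R^k$ or $Q$. Let $F$ be a homeomorphism of $\R^n$. Suppose that $F$ and $F^{-1}$ are uniformly continuous in the quasihyperbolic metrics of the components of $\R^n\setminus A$ and $\R^n\setminus F(A)$. Then $F|_A$ extends to a quasiconformal homeomorphism $F'$ of $\R^n$. If also $F|_A$ is bilipschitz and $d(F(y),F(A))$ is comparable to $d(y,A)$, then $F'$ is bilipschitz. The constants depend only on $n$ and the data in the hypotheses.
\end{Le}

\begin{proof}
Define $F'$ on each component of $\R^n\setminus A$ by Theorem \ref{tv}, and put $F'=F$ on $A$. Points at quasihyperbolic distance at most $1$ have comparable distances to the boundary, and
$$|F'(y)-F(y)|\le2\,d(F(y),F(A)).$$
So $F'$ is a continuous bijection of $\R^n$, hence a homeomorphism.

At $y\notin A$, the upper and lower infinitesimal stretching of $F'$ are both comparable to $d(F(y),F(A))/d(y,A)$. Hence $F'$ is quasiconformal off $A$. The set $A$ has $\sigma$-finite $(n-1)$-measure and is therefore removable \cite[Theorem 35.1]{V2}.

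Under the additional hypotheses, $F'$ is Lipschitz on $A$ and locally Lipschitz, with a fixed constant, off $A$. Divide a segment at its first and last points in $A$. This shows that $F'$ is Lipschitz. The same argument applies to the inverse.
\end{proof}

\begin{Prop}\label{global}
Let $n\ge5$, and let $\cK\subset\cH$ be compact. Let $f:\R^k\to\R^n$ be $\eta$-quasisymmetric, and suppose that every rescaling of $f$ extends to an element of $\cK$. Then $f$ has a quasiconformal extension to $\R^n$. If $f$ is $L$-bilipschitz, the extension is bilipschitz, with constant depending only on $L$, $\eta$, $\cK$ and $n$.
\end{Prop}

\begin{proof}
Let $\cF$ consist of all embeddings that satisfy these hypotheses with the given $\eta$ and $\cK$. It satisfies $(*)$ and is closed under rescaling. Apply Proposition \ref{solid} to the rescaling of $f$ at $((-i,\dots,-i),2i)$, and undo the rescaling. We get an embedding of $N([-i,i]^k,ci)$ that equals $f$ on $[-i,i]^k$. Its rescalings at all points of $[-i,i]^k\times(0,2i]$, restricted to $B(c/2)$, lie in a solid family that depends only on $\cF$.

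As $i\to\infty$, a subsequence converges locally uniformly to a map $F:\R^n\to\R^n$ that extends $f$. All the maps $F_z|_{B(c/2)}$ lie in the closure of that solid family. In particular $F$ is injective. Its image contains balls about $f(0)$ of radius comparable to $s(0,t)$ for every $t$, so it is onto. Replacing $t$ by $4t/c$, we see that the maps $F_z|_{B(2)}$ also lie in a solid family depending only on $\cF$.

Let $y\notin\R^k$. Let $x$ be its projection to $\R^k$, and put $t=|y-x|$ and $z=(x,t)$. By solidity, $|F(y)-f(x)|\le Cs(z)$. Also $F(B(y,t/2))$ contains $B(F(y),s(z)/C)$ and misses $f(\R^k)$. Hence
\begin{equation}\label{dist}
s(z)/C\le d(F(y),f(\R^k))\le Cs(z).
\end{equation}
By \eqref{dist}, the solidity of $F_z|_{B(2)}$ says that $F$ and $F^{-1}$ have a uniform quasihyperbolic modulus of continuity at $y$ and $F(y)$. If $f$ is $L$-bilipschitz, then $t/L\le s(z)\le Lt$. Now apply Lemma \ref{modify}.
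\end{proof}

\head{Proof of Theorem \ref{main} for $n\ge5$}

The rescalings of $f$ belong to the compact set of $L^2$-bilipschitz embeddings that fix $0$. The image of such an embedding has dimension $k<n-2$. By Lemma \ref{dim} and Theorem \ref{taming}(1), all these embeddings are flat. Lemma \ref{lift} gives a compact set $\cK$ of extensions, depending only on $L$, $k$ and $n$. Apply Proposition \ref{global}. \qed

\head{Proof of Theorem \ref{qs} and Corollary \ref{cor2}}

Composing with a reflection in a hyperplane that contains $\R^k$, we may take all extensions to preserve orientation. Normalized quasiconformal homeomorphisms of bounded dilatation form a compact set, so (a) implies (b). Proposition \ref{global} shows that (b) implies (a), and gives the last assertion of the theorem.

If (b) holds, every weak tangent is flat, which gives (c) when $n-k\ne2$. Conversely, assume (c) and $n-k\ne2$. The weak tangents form a compact set that contains all the rescalings. They are flat by Theorem \ref{taming}(1), so Lemma \ref{lift} gives (b).

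In the corollary we have $k<n-2$. The Assouad dimension does not increase under limits of rescalings, and it bounds the Hausdorff dimension. So (c) holds by Lemma \ref{dim}. \qed

\head{Proof of Corollary \ref{cor1}}

We use Theorem \ref{main}, whose case $n=4$ is proved independently in Section \ref{s7}.

(1) After a rotation, the embedding $f$ fixes $\infty\in S^k$. The chordal metric $q$ satisfies
$$|x-y|=\frac{2q(x,y)}{q(x,\infty)\,q(y,\infty)}.$$
So $f$ restricts to a bilipschitz embedding of $\R^k$, with $|f(0)|$ bounded in terms of $L$. Extend it by Theorem \ref{main}. The extension changes $q(\cdot,\infty)$ by a bounded factor. By the same formula it is bilipschitz for $q$.

(2) Let $n\ge5$. We may assume that the given point is the center of $Q$ and that $f$ is bilipschitz on $Q^+$. By Lemma \ref{dim} and Theorem \ref{taming}(1), $f|_{Q^+}$ extends to a flat embedding of $\R^k$, which we again call $f$.

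Consider a sequence $z_i=(x_i,t_i)$ in $Q\times(0,1]$. If $t_i\to0$, a subsequence of the $f_{z_i}$ converges to a bilipschitz embedding of $\R^k$, which is flat. The convergence is uniform in the spherical metric, because $f(\R^k\setminus Q^+)$ is at positive distance from $f(Q)$. Otherwise a subsequence converges to a rescaling of $f$. By Lemma \ref{lift}, the family $\cF=\{f\}$ satisfies $(*)$.

Proposition \ref{solid} gives an orientation preserving embedding $F$ of the cell $U_0$. It extends, by $F^0$, over a collar of $\partial U_0$. By the Schoenflies and stable homeomorphism theorems \cite{Ki}, $F$ extends to a homeomorphism of $\R^n$ that is the identity near infinity. The hypotheses of Lemma \ref{modify}, with $A=Q$, hold near $Q$ by the argument for \eqref{dist}. They hold near infinity, and by compactness they hold in between. So $f|_Q$ has a bilipschitz extension.

Let $n=4$, so that $k=1$. Choose points of differentiability $a<b$ on either side of the given point, with $f$ bilipschitz on $[a,b]$. Prolong $f|_{[a,b]}$ by short tangent segments at both ends. Continue by disjoint polygonal paths that avoid the arc and end in opposite rays. The result is a bilipschitz embedding of $\R$, and Theorem \ref{main} applies. \qed

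\section{Curves in $\R^4$}\label{s7}

It remains to prove Theorem \ref{main} for an $L$-bilipschitz embedding $f:\R\to\R^4$. We join tubes as in Section \ref{s4}, but now the tubes can be made smooth by the general position methods of classical taming theory (see \cite{DV}). In this section \emph{uniform} means depending only on $L$. An embedding or isotopy is \emph{uniformly smooth} if it has uniform bilipschitz constants and uniform bounds on its derivatives of each positive order. Put $Z(r)=\{(x,v)\in\R\times\R^3:|v|\le r\}$.

We use general position uniformly along the line, in the following way. The object to be perturbed is divided into pieces of bounded size, indexed by $\Z$. Up to integer translations the pieces lie in a compact family, and pieces with distant indices do not interact. The condition required of a piece and its neighbors is open, and it can be achieved by an arbitrarily small local perturbation. By compactness, for each $\epsilon>0$ a finite list of $\epsilon$-small perturbations suffices to achieve it with a definite margin. We treat the indices one residue class at a time, modulo a large uniform integer. At each stage we take $\epsilon$ so small that half of each earlier margin survives. The final margins are uniform.

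\begin{Le}\label{tube4}
There is a uniformly smooth, orientation preserving embedding $T:Z(1)\to\R^4$ such that $f(\R)\subset T(Z(1/8))$ and $|T(x,0)-f(x)|$ is uniformly bounded.
\end{Le}

\begin{proof}
Mollify $f$ at unit scale and put the result in general position. This gives a uniformly smooth embedding $\gamma$ of $\R$ at uniformly bounded distance from $f$. A parallel normal frame gives a thin, uniformly smooth, orientation preserving tube $T':Z(1)\to\R^4$ with core $\gamma$. We move $f(\R)$ into $T'(Z(1/8))$ by three uniformly smooth diffeomorphisms of uniformly bounded displacement.

Let $X$ be the set of points with at least two coordinates in $\Z+\frac12$. It is a locally finite union of $2$-planes, so almost every translate of $f(\R)$ misses it. By general position, a diffeomorphism $\psi_1$ near the identity moves $f(\R)$ to a uniform distance $\rho>0$ from $X$.

A point of $\psi_1f(\R)$ has at most one coordinate within $\rho/2$ of $\Z+\frac12$. Apply to each coordinate a diffeomorphism of $\R$ that commutes with integer translations, fixes $\frac12\Z$, and pushes all points not within $\rho/2$ of $\Z+\frac12$ close to $\Z$. For any given $\epsilon>0$, this yields a diffeomorphism $\psi_2$ with $\psi_2\psi_1f(\R)\subset N(\Gamma,\epsilon)$. Here $\Gamma$ is the union of the edges of the integer lattice within distance $10$ of $f(\R)$.

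Extend $f^{-1}$ to an $L$-Lipschitz function $\phi:\R^4\to\R$. Subdivide the edges of $\Gamma$ into uniformly many parts, so that the piecewise linear interpolation of $\gamma\circ\phi$ on $\Gamma$ lies in $T'(Z(1/64))$. Move each vertex $v$ linearly to a point near $\gamma(\phi(v))$, keeping the edges straight. A collision between disjoint simplices imposes four equations on at most three variables. So general position of the terminal points gives an isotopy of $\Gamma$ through uniformly bilipschitz embeddings.

The velocity field of this isotopy is uniformly bounded and Lipschitz. Extend it to $[0,1]\times\R^4$ with the same properties, and mollify it at a small uniform scale. By Gronwall's inequality, the time one map $\psi_3$ of the resulting flow sends $\Gamma$ into $T'(Z(1/16))$. The map $\psi_3$ does not depend on $\epsilon$. Choose $\epsilon$ so that $\psi_3(N(\Gamma,\epsilon))\subset T'(Z(1/8))$, and put $T=(\psi_3\psi_2\psi_1)^{-1}\circ T'$.
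\end{proof}

Apply the lemma to $x\mapsto2^jf(2^{-j}x)$ and scale back. We obtain tubes $T_j:Z(2^{-j})\to\R^4$ for all $j\in\Z$. The image of $T_j$ lies within $C2^{-j}$ of $f(\R)$, and $T_j(Z(2^{-j}/4))$ contains the $2^{-j}/C$-neighborhood of $f(\R)$. Hence there is a uniform $m\ge2$ such that the image of $T_{j+m}$ lies in $T_j(Z(2^{-j}/4))$.

\begin{Le}\label{join4}
There is a uniformly bilipschitz diffeomorphism $g_j$ of $\R^4$ that equals $T_j^{-1}T_{j+m}$ on $Z(2^{-j-m-1})$ and is the identity outside $Z(2^{-j}/3)$.
\end{Le}

\begin{proof}
We may take $j=0$. Then $h=T_0^{-1}T_m$ is a uniformly smooth embedding of $Z(2^{-m})$ in $Z(1/4)$, with uniformly bounded displacement. It suffices to join $h$ to the inclusion by a uniformly smooth isotopy inside $Z(1/3)$. Cutting off the velocity field then gives $g_0$.

A generic one-parameter family of curves in $\R^4$ consists of embeddings. So the straight homotopy from $x\mapsto h(x,0)$ to $x\mapsto(x,0)$ can be perturbed, keeping its ends, to a uniformly smooth isotopy. After extending this isotopy inside $Z(1/3)$, we may assume that $h$ fixes the axis.

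The derivative $\Lambda(x)=Dh(x,0)$ then lies in a uniform compact subset of the group of orientation preserving linear maps that fix $e_1$. This group deformation retracts to $SO(3)$. Lift the resulting curve in $SO(3)$ to $S^3$. By general position it can be moved a uniform distance away from one point, and then contracted. Thus $\Lambda$ is homotopic to the constant identity map, with uniform bounds.

On $Z(r)$, for a small uniform $r$, linear interpolation is a uniformly smooth isotopy from $h$ to the map $(x,v)\mapsto(x,0)+\Lambda(x)(0,v)$. The homotopy of $\Lambda$ continues this isotopy to the inclusion. Precede these isotopies by the normal contraction of $Z(2^{-m})$ to $Z(r)$, and follow them by its reverse.
\end{proof}

\head{Proof of Theorem \ref{main} for $n=4$}

For $j\in m\Z$ put $F=T_j\circ g_j$ on $Z(2^{-j-1})\setminus Z(2^{-j-m-1})$, and put $F=f$ on $\R$. The formulas match by Lemma \ref{join4}. The sets $T_j(Z(2^{-j-1}))$ are nested, with union $\R^4$ and intersection $f(\R)$. So $F$ is a bijection. It is continuous along $\R$, since $|F(x,v)-f(x)|\le C|v|$. Off $\R$ it is locally bilipschitz with a uniform constant. As at the end of the proof of Lemma \ref{modify}, $F$ is uniformly bilipschitz. \qed

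\section{Open questions}\label{s8}

The constant in Theorem \ref{main} comes from compactness, and the proof gives no estimate for it. In the plane a linear bound holds; see \cite{Ko}.

\begin{question}
For fixed $n$, can $L'$ in Theorem \ref{main} be bounded by a polynomial in $L$?
\end{question}

Conditions (a) and (b) of Theorem \ref{qs} are equivalent in codimension two as well. Our proof of Lemma \ref{lift} does not apply there, because close locally flat embeddings can be knotted differently.

\begin{question}
Let $f:\R^{n-2}\to\R^n$ be a quasisymmetric embedding all of whose weak tangents are flat. Does $f$ have a quasiconformal extension?
\end{question}

Finally, the argument of Section \ref{s7} is special to curves.

\begin{question}
Are conditions \emph{(a)} and \emph{(b)} of Theorem \ref{qs} equivalent when $n=4$ and $k=2$ or $3$?
\end{question}

\end{document}
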